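\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introconj}[introthm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\NN{\mathcal{N}}
\newcommand\LL{\mathcal{L}}
\newcommand\II{\mathcal{I}}
\newcommand\g{\mathfrak{g}}
\newcommand\B{\mathsf{B}}
\newcommand\bS{\overline{S}}
\newcommand\tG{\widetilde{\Gamma}}
\newcommand\sHom{\mathcal{H}om}
\newcommand\sEnd{\mathcal{E}nd}
\newcommand\sExt{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
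\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Severi degrees and representations of $E_r$]{Severi degrees of del Pezzo surfaces and representations of $E_r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The numbers of curves of a given genus on a del Pezzo surface of degree $9-r$ are invariant under the Weyl group of type $E_r$. We prove that, in every genus and every anticanonical degree, they are the weight multiplicities of a finite dimensional representation of the Lie algebra $E_r$. This follows from an extension of the Abramovich--Bertram--Vakil formula from nodes to arbitrary Du Val singularities: when a del Pezzo surface degenerates, the curves converging to a given curve of the singular surface are counted by a representation of the corresponding ADE Lie algebra. We construct this representation from vanishing cycles on moduli spaces of one-dimensional sheaves.
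\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Backgrounds}

Let $X_r$ be the blow-up of the complex projective plane at $r\le 8$ general points, and let $K$ be its canonical class. The \emph{degree} of a class $\beta\in\Pic X_r$ is $k=-K\cdot\beta$. For $k\ge1$ and $g\ge0$, the \emph{Severi degree} $N^g(\beta)$ is the number of integral curves of geometric genus $g$ in a general linear subspace of $|\beta|$ of codimension $k+g-1$. It is also the number of such curves through $k+g-1$ general points, and it is the genus $g$ Gromov--Witten invariant of $X_r$ with point insertions \cite{GP,Va}. Algorithms computing these numbers are given in \cite{GP,Va,Br}.

For $r\geq3$ the lattice $K^\perp$ is, up to sign, the root lattice of type $E_r$, where $E_3=A_2\times A_1$, $E_4=A_4$ and $E_5=D_5$. The function $N^g$ is invariant under the Weyl group, which acts by Cremona transformations.

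String theory predicts more than a Weyl group symmetry: the BPS states of the threefold $\mathrm{Tot}(K)$ should form representations of the Lie algebra $E_r$ \cite{MoS,KMV,HKP}. On the sheaf-theoretic side this is explained by the Lie algebra actions on the homology of moduli spaces constructed by Nakajima \cite{N03} and Yoshioka \cite{Yo}. We consider the corresponding problem for the curves on the surface itself: \emph{are the Severi degrees the weight multiplicities of a representation of $E_r$?} To our knowledge, only the restriction of this statement to products of commuting root subalgebras $\mathfrak{sl}_2$ was known, through the formula of Abramovich--Bertram and Vakil \cite{AB,Va,BP}. We give an affirmative answer in all genera.

\subsection{Severi degrees as weight multiplicities}

Let $3\le r\le8$. Let $H$ be the class of a line and $\varepsilon_1,\dots,\varepsilon_r$ the exceptional classes. Put
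\begin{equation}\label{eq:simple}
C_i:=\varepsilon_i-\varepsilon_{i+1}\quad(i<r),\qquad C_r:=H-\varepsilon_1-\varepsilon_2-\varepsilon_3 .
\end{equation}
The matrix $(-C_i\cdot C_j)$ is the Cartan matrix of $E_r$. The \emph{weight} of a class $\beta$ is $\wt\beta:=\sum_i(\beta\cdot C_i)\varpi_i$, where the $\varpi_i$ are the fundamental weights. A class is determined by its degree and its weight.

For a representation $V$, we write $V[\beta]$ for the weight space of weight $\wt\beta$. We call $\gamma$ \emph{dominant} if $\wt\gamma$ is dominant. In that case $V(\gamma)$ denotes the irreducible representation of highest weight $\wt\gamma$.

\begin{introthm}\label{thm:main}
Let $3\le r\le 8$, $k\ge1$ and $g\ge0$. There exists a finite dimensional representation $V^g_k$ of the Lie algebra $E_r$ such that
\[
N^g(\beta)=\dim V^g_k[\beta]
\]
for every class $\beta\in\Pic X_r$ of degree $k$.
\end{introthm}

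The following decompositions are computed from the genus $0$ numbers of \cite{GP}. We label irreducible representations by their dimensions and do not distinguish duals. Here $\mathbf{351}=\Lambda^2\mathbf{27}$.
\[
\begin{array}{c|c|l|l}
r&k&\text{non-zero values of }N^0&V_k^0\\ \hline
6&3&1,\ 12&\mathbf{78}+6\cdot\mathbf{1}\\
6&4&1,\ 12&\mathbf{351}+7\cdot\mathbf{27}\\
6&5&1,\ 12,\ 96&\mathbf{1728}+8\cdot\mathbf{351}+40\cdot\mathbf{27}\\
8&1&1,\ 12&\mathbf{248}+4\cdot\mathbf{1}\\
8&2&1,\ 12,\ 90&\mathbf{3875}+5\cdot\mathbf{248}+15\cdot\mathbf{1}
\end{array}
\]

Weyl group invariance alone gives a virtual representation. Thus Theorem~\ref{thm:main} is a positivity statement, and it yields the following inequalities.

\begin{introcor}\label{cor:main}
Fix $r$, $k$ and $g$ as above. For a weight $\mu$, put $n(\mu):=N^g(\beta)$ if $\mu=\wt\beta$ for a class $\beta$ of degree $k$, and $n(\mu):=0$ otherwise.
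\begin{enumerate}
\item Let $\delta:=\sum_i\varpi_i$. For each dominant weight $\lambda$ we have
\[
\sum_{w\in W(E_r)}\mathrm{sgn}(w)\,n(\lambda+\delta-w\delta)\ge0 .
\]
\item For each $\beta$ of degree $k$ we have $N^g(\beta)\ge\sum_\gamma\dim V(\gamma)[\beta]$. Here $\gamma$ runs over the dominant classes of degree $k$ which contain a smooth connected curve of genus $g$.
\end{enumerate}
\end{introcor}

\subsection{Relation with the Abramovich--Bertram--Vakil formula}

Let $S$ be a weak del Pezzo surface obtained from $\PP^2$ by $r$ blow-ups, so that $S$ is a degeneration of $X_r$. Its $(-2)$-curves form the Dynkin diagram of a simply-laced semisimple Lie algebra $\g$. Contracting them gives a surface $\bS$ with Du Val singularities. We define weights for $\g$ as above, using the $(-2)$-curves as the $C_i$.

Fix a coset $\B\subset\Pic S$, of degree $k\geq 1$, of the lattice spanned by the $(-2)$-curves. It determines a complete linear system $\PP$ of Weil divisors on $\bS$.

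\begin{introthm}\label{thm:ADE}
Let $L\subset\PP$ be a general linear subspace of codimension $k+g-1$. To each of the finitely many integral curves $\Gamma\in L$ of geometric genus $g$ one can attach a finite dimensional representation $V_\Gamma$ of $\g$, so that
\[
N^g(\beta)=\sum_\Gamma\dim V_\Gamma[\beta]\qquad\text{for all }\beta\in\B .
\]
Under a general deformation of $(S,L)$, the summand $\dim V_\Gamma[\beta]$ is the number of curves counted by $N^g(\beta)$ which converge to $\Gamma$.
\end{introthm}

Suppose that $S$ has a single $(-2)$-curve, and that the strict transform of $\Gamma$ meets it $m$ times. The formula of \cite{AB,Va} gives binomial coefficients as multiplicities, which means that $V_\Gamma=(\C^2)^{\otimes m}$. Theorem~\ref{thm:main} is the opposite extreme, where all the classes \eqref{eq:simple} are $(-2)$-curves.

The proof has three steps. First, the moduli spaces of stable sheaves on $S$ with classes in $\B$ all map to one moduli space of sheaves on $\bS$. These maps are semismall, and the multiplicities in their decomposition theorems are weight multiplicities of $\g$. Second, we take vanishing cycles for a general function on $L$ at $\Gamma$. They turn each summand into a constant sheaf on the Jacobian of the normalization of $\Gamma$. The ranks of these sheaves are the multiplicities of the irreducible constituents of $V_\Gamma$. Third, we deform $S$ and show that the vanishing cycles count curves.

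\subsection{A further problem: the Kac--Moody case}

For $r\ge9$ the classes \eqref{eq:simple} define an infinite dimensional Kac--Moody algebra $E_r$.

\begin{introconj}
For $r\geq 9$ and $k\ge1$, the genus $0$ Gromov--Witten invariants of degree $k$ of the plane blown up at $r$ points are the weight multiplicities of a direct sum of integrable highest weight modules of $E_r$.
\end{introconj}

We do not prove this. Our argument uses the contraction $S\to\bS$, which exists only in finite type.

\subsection{Related topics}

\paragraph{\textbf{Curve counting by sheaves}}
Counting rational curves through compactified Jacobians goes back to Yau--Zaslow \cite{YZ}, Beauville \cite{Be} and Fantechi--G\"ottsche--van Straten \cite{FGS}. The relation between the critical points of the support map and the Severi strata, which underlies \S\ref{sec:rep}, appears for locally planar curves in \cite{FGS} and in the work of Migliorini--Shende \cite{MS}. The use of sheaves of Euler characteristic $1$ to remove the polarization follows Katz \cite{Ka}.

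\smallskip
\paragraph{\textbf{Quiver varieties}}
The description of sheaves near a configuration of $(-2)$-curves by quiver varieties is due to Nakajima \cite{N03} and Yoshioka \cite{Yo}. We prove the version that we need in \S\ref{sec:decomp}. The new steps are those of \S\ref{sec:rep} and \S\ref{sec:comparison}.

\subsection{Organization of the paper}

Section~\ref{sec:notation} fixes the notation and states the known results that we use. The three steps above occupy \S\ref{sec:decomp}, \S\ref{sec:rep} and \S\ref{sec:comparison} respectively. The results of this introduction are proved in \S\ref{subsec:final}.

\section{Notation and definitions}\label{sec:notation}

\subsection{Curves on weak del Pezzo surfaces}

We work over $\C$. Let $S$ be obtained from $\PP^2$ by $r\le8$ successive blow-ups, and assume that $-K$ is nef. The integral curves of degree $0$ are the $(-2)$-curves $C_1,\dots,C_n$. Let $\g$ be the semisimple Lie algebra with Cartan matrix $a_{ij}:=-C_i\cdot C_j$. Then $\wt C_i=-\alpha_i$, where the $\alpha_i$ are the simple roots.

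Let $\pi\colon S\to\bS$ be the contraction of the $C_i$. We have $R\pi_*\OO_S=\OO_{\bS}$. The canonical sheaf of $\bS$ is an anti-ample line bundle, and it pulls back to that of $S$. We denote both by $K$.

Fix a coset $\B$ of $\bigoplus_i\Z C_i$ of degree $k\ge1$. Fix $g\ge0$, and put
\[
c:=k+g-1 .
\]
Let $\PP$ be the projective space of lines in $H^0(S\setminus\bigcup C_i,\OO(\beta))$ for $\beta\in\B$. It does not depend on $\beta$, and its points are effective Weil divisors on $\bS$. Push-forward embeds each $|\beta|$, $\beta\in\B$, linearly in $\PP$. The case $S=\bS=X_r$ is allowed. In that case $\B=\{\beta\}$ and $\PP=|\beta|$.

The \emph{genus} of an effective divisor is the sum of the geometric genera of its distinct components. An integral curve is \emph{immersed} if all its branches are smooth.

\begin{lem}\label{lem:severi}
A general linear subspace $L\subset\PP$ of codimension $c$ contains only finitely many divisors of genus at most $g$. Each of them is integral of genus $g$. If $S=X_r$, each of them is immersed.
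\end{lem}

\begin{proof}
Consider an irreducible family of integral curves on $S$ of genus $g'$ and degree $k'\ge1$. Let $f\colon\widetilde C\to S$ be the normalization of a general member, with ramification divisor $R$. The dimension of the family is at most the number of sections of the normal sheaf of $f$ modulo torsion \cite[\S3B]{HM}. This number is
\[
h^0\bigl(\omega_{\widetilde C}\otimes f^*K^{-1}(-R)\bigr)\le h^0(\omega_{\widetilde C}\otimes f^*K^{-1})=k'+g'-1 .
\]
Hence the divisors in $\PP$ whose distinct components have degrees $k_j$ and genera $g_j$ form a set of dimension at most $\sum_j(k_j+g_j-1)$. If $\sum g_j\le g$, this is at most $c$, with equality only for integral curves of genus $g$. The first two assertions follow.

For $k\ge2$ the bundle $\omega_{\widetilde C}\otimes f^*K^{-1}$ has degree at least $2g$, so it has no base points. Thus $R=0$ for a general member of a family of dimension $c$. For $k=1$, an integral curve on $X_r$ is a $(-1)$-curve or an anticanonical curve on $X_8$. The latter is smooth or nodal, since the eight points are general.
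\end{proof}

\subsection{Stable sheaves}

\begin{definition}
A coherent sheaf $E$ with one-dimensional support on a projective surface is \emph{stable} if $\chi(E)=1$ and $\chi(E')\le0$ for every subsheaf $E'\subsetneq E$. Equivalently, $\chi(E)=1$ and every non-zero quotient of $E$ has $\chi\ge1$.
\end{definition}

Such a sheaf is pure. For $\chi=1$ the condition agrees with both stability and semistability in the sense of Simpson, for any polarization. So there are fine projective moduli spaces, also in families \cite{Si,HL}.

Let $M_\beta$ be the moduli space of stable sheaves on $S$ with $c_1=\beta$. Let $\overline M$ be that of stable sheaves of degree $k$ on $\bS$. The Fitting support defines a morphism
\[
\sigma\colon M_\beta\longrightarrow|\beta|\subset\PP .
\]

\begin{lem}\label{lem:smooth}
For $\beta\in\B$ and $E\in M_\beta$ we have $\Ext^2(E,E)=0$. Hence $M_\beta$ is empty or smooth of dimension $\beta^2+1$, and it is non-empty for only finitely many $\beta\in\B$.
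\end{lem}

\begin{proof}
Let $I$ be the image of a non-zero map $E\to E\otimes K$. Then $\chi(I)\ge1$, and $\chi(I\otimes K^{-1})\ge\chi(I)$ because $-K$ is nef. Stability forces $I\otimes K^{-1}=E$. This gives $\chi(I)=1-k\le0$, a contradiction. Now apply Serre duality and the Riemann--Roch formula $\chi(E,E')=-c_1(E)\cdot c_1(E')$. Finiteness holds because $\bigoplus_i\Z C_i$ is negative definite.
\end{proof}

\subsection{Preprojective algebras}

Let $\NN$ be the category of coherent sheaves $N$ on $S$ with $R\pi_*N=0$. It is closed under kernels, cokernels and extensions. Let $\Pi$ be the preprojective algebra of the Dynkin diagram of $\g$. The McKay correspondence \cite{KV,VdB} identifies $\NN$ with the category of finite dimensional $\Pi$-modules, compatibly with flat families. The simple modules correspond to $S_i:=\OO_{C_i}(-1)$. Thus a module of dimension vector $v$ has $c_1=\sum v_iC_i$.

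For $w\in\Z_{\ge0}^n$, let $P_w$ be the projective module with top $\bigoplus S_i^{w_i}$. Let $\Gr(v,w)$ be the projective variety of quotient modules of $P_w$ of dimension vector $v$. It is homeomorphic to Nakajima's Lagrangian quiver variety \cite{Lu,ST}, so the following holds.

\begin{thm}[\cite{N94,N98}]\label{thm:nakajima}
The variety $\Gr(v,w)$ is empty or of pure dimension $\sum_iv_iw_i-\frac12\sum_{i,j}a_{ij}v_iv_j$. The number of its irreducible components is the multiplicity of the weight $\sum w_i\varpi_i-\sum v_i\alpha_i$ in the irreducible $\g$-module of highest weight $\sum w_i\varpi_i$.
\end{thm}

\subsection{Perverse sheaves}

\begin{thm}[\cite{BM,dCM}]\label{thm:semismall}
Let $\rho\colon M\to Y$ be a projective morphism, with $M$ smooth of dimension $d$. For an irreducible closed $Z\subset\rho(M)$, let $d_Z$ be the dimension of the fibre over a general point of $Z$. Assume that $\rho$ is \emph{semismall}, that is, $\dim Z+2d_Z\le d$ for all $Z$. Then
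\[
R\rho_*\C[d]\cong\bigoplus_{\dim Z+2d_Z=d}IC(Z,\mathcal V_Z).
\]
Here $\mathcal V_Z$ is the permutation local system on the $d_Z$-dimensional components of the fibres over a dense open subset of $Z$.
\end{thm}

For a holomorphic function $f$, let $\phi_f$ be the vanishing cycle functor, shifted so that it preserves perversity. It commutes with proper push-forward and with smooth pull-back. On a manifold, $\phi_f\C$ is supported on the critical locus. See \cite{Di} for these facts.

If $Z$ is a compact union of connected components of the critical locus of $f$ on a $d$-dimensional manifold, we put
\[
\Phi^*(Z,f):=\bigoplus_{z\in f(Z)}H^*\bigl(Z\cap f^{-1}(z),\ \phi_{f-z}\C[d]\bigr).
\]

\section{Weight multiplicities in the moduli of sheaves}\label{sec:decomp}

\subsection{The contraction of $M_\beta$}\label{subsec:contraction}

\begin{lem}\label{lem:push}
Let $\beta\in\B$ and $E\in M_\beta$. Then $\pi^*\pi_*E\to E$ is surjective, $R^1\pi_*E=0$, and $\pi_*E$ is stable.
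\end{lem}

Since $R^1\pi_*$ vanishes, $\pi_*$ sends a flat family of such sheaves to a flat family and commutes with base change. We get a projective morphism
\[
\rho_\beta\colon M_\beta\to\overline M\times\PP,\qquad E\mapsto(\pi_*E,\sigma(E)).
\]
Let $Y$ be the union of the images for $\beta\in\B$, with its reduced structure. The second coordinate of a point of $Y$ is determined by the first. So we denote points of $Y$ by sheaves $F$ on $\bS$.

\begin{prop}\label{prop:fibre}
Let $F\in Y$.
\begin{enumerate}
\item There is a unique stable sheaf $F^\circ$ on $S$ with $\pi_*F^\circ\cong F$ and $\Hom(S_i,F^\circ)=0$ for all $i$. Its class $\gamma\in\B$ is dominant.
\item Put $w_i:=\gamma\cdot C_i$. For $\beta=\gamma+\sum v_iC_i$, the fibre $\rho_\beta^{-1}(F)$ is homeomorphic to $\Gr(v,w)$. The quotient of $P_w$ corresponding to $E$ is isomorphic to the largest subsheaf of $E$ lying in $\NN$.
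\end{enumerate}
\end{prop}

For dominant $\gamma\in\B$, put $Y_\gamma^\circ:=\{F\in Y\mid c_1(F^\circ)=\gamma\}$. The map $\rho_\gamma$ sends the open subset
\[
\{E\in M_\gamma\mid\Hom(S_i,E)=0\text{ for all }i\}
\]
bijectively onto $Y^\circ_\gamma$. Hence the closure $Y_\gamma$ of $Y_\gamma^\circ$ is empty or of pure dimension $\gamma^2+1$. Let $\II_\gamma$ be the intersection complex of $Y_\gamma$ with trivial coefficients.

\begin{thm}\label{thm:decomp}
For each $\beta\in\B$ the map $\rho_\beta$ is semismall, and
\[
R\rho_{\beta*}\C[\beta^2+1]\cong\bigoplus_{\gamma\in\B\text{ dominant}}\II_\gamma\otimes V(\gamma)[\beta].
\]
\end{thm}

\subsection{Proofs of the statements in \S\ref{subsec:contraction}}

The fibres of $\pi$ have dimension at most one, and $R^1\pi_*\OO_S=0$. Therefore $R^1\pi_*$ vanishes on every quotient of a sheaf pulled back from $\bS$. We use this repeatedly.

\begin{proof}[Proof of Lemma~\ref{lem:push}]
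Let $E_0$ be the image of $\pi^*\pi_*E\to E$, and let $Q:=E/E_0$. We have $\pi_*E_0=\pi_*E$ and $R^1\pi_*E_0=0$. Hence $\pi_*Q=0$ and $\chi(Q)=-\operatorname{length}R^1\pi_*Q\le0$. By stability $Q=0$. So $R^1\pi_*E=0$, and $F:=\pi_*E$ has $\chi(F)=1$.

Let $F'\subsetneq F$, and let $E'$ be the image of $\pi^*F'\to E$. Then $F'\subset\pi_*E'$, with quotient of finite length. If $E'\ne E$, then $\chi(F')\le\chi(\pi_*E')=\chi(E')\le0$. If $E'=E$, then $F/F'$ has finite positive length, and again $\chi(F')\le0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibre}]
The identity $R\pi_*L\pi^*F=F$ gives an exact sequence
\[
0\to R^1\pi_*L_1\pi^*F\to F\to\pi_*\pi^*F\to0 .
\]
The first term has finite length and $F$ is pure. So $R\pi_*\pi^*F=F$.

By Lemma~\ref{lem:push}, a stable sheaf $E$ with $\pi_*E\cong F$ is $\pi^*F/N$ for a subsheaf $N\in\NN$. This subsheaf is determined by $E$, since $\Aut F=\C^*$.

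Conversely, let $E=\pi^*F/N$ with $N\in\NN$. Then $R\pi_*E=F$. Let $Q$ be a non-zero quotient of $E$, and let $F''$ be the image of $F\to\pi_*Q$. It is non-zero by adjunction, and it has finite colength in $\pi_*Q$. Hence $\chi(Q)=\chi(\pi_*Q)\ge\chi(F'')\ge1$. So $E$ is stable.

The image of an object of $\NN$ in any such $E$ lies in $\NN$. Indeed its $R^1\pi_*$ vanishes, and its $\pi_*$ is a subsheaf of $F$ of finite length. In particular $\pi^*F$ has a largest subsheaf $P$ in $\NN$. The sheaf $F^\circ:=\pi^*F/P$ is the only one of the sheaves $E$ above with $\Hom(S_i,E)=0$ for all $i$.

We now identify $P$. By adjunction, $R\Hom(L\pi^*F,S_i)=0$. The truncation triangle of $L\pi^*F$ then gives
\[
\Hom(\pi^*F,S_i)=\Ext^1(\pi^*F,S_i)=0.
\]
In particular $\Hom(F^\circ,S_i)=0$. Since $S_i\otimes K\cong S_i$, Serre duality gives $\Ext^2(F^\circ,S_i)=0$. Applying $\Hom(-,S_i)$ to $0\to P\to\pi^*F\to F^\circ\to0$, we obtain
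\[
\Ext^1(P,S_i)=0,\qquad \dim\Hom(P,S_i)=\dim\Ext^1(F^\circ,S_i)=-\chi(F^\circ,S_i)=\gamma\cdot C_i .
\]
Thus $\gamma$ is dominant and $P\cong P_w$.

Finally, $E=\pi^*F/N$ is an extension of $F^\circ$ by $P/N$. So $P/N\mapsto\pi^*F/N$ is a bijective morphism of projective varieties from $\Gr(v,w)$ to $\rho_\beta^{-1}(F)$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
By Proposition~\ref{prop:fibre} and Theorem~\ref{thm:nakajima}, a fibre of $\rho_\beta$ over $Y_\gamma^\circ$ has $\dim V(\gamma)[\beta]$ irreducible components. Each has dimension
\[
\sum_iv_iw_i-\tfrac12\sum_{i,j}a_{ij}v_iv_j=\tfrac12(\beta^2-\gamma^2).
\]
Hence $\rho_\beta$ is semismall. The subvarieties $Z$ occurring in Theorem~\ref{thm:semismall} are exactly the irreducible components of those $Y_\gamma$ with $V(\gamma)[\beta]\ne0$.

It remains to show that the local systems are trivial. Two surjections from the projective module $P_w$ onto the same module differ by an automorphism of $P_w$. The group $\Aut P_w$ is connected, so it preserves every component $A$ of $\Gr(v,w)$. Thus whether a quotient lies in $A$ depends only on its isomorphism class.

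Consider the sheaves $E\in\rho_\beta^{-1}(Y^\circ_\gamma)$ whose largest subsheaf in $\NN$ is isomorphic to a member of $A$. They form a constructible set. By Proposition~\ref{prop:fibre}(2), this set meets every fibre in exactly the component $A$. Therefore the monodromy fixes each component.
\end{proof}

\section{The representation attached to a curve}\label{sec:rep}

\subsection{The derivative of the support map}

Let $\Gamma\in\PP$ be an integral curve of genus $h$, with normalization $\nu\colon\tG\to\Gamma$. Dualizing the ideal sequence of $\Gamma$ gives
\[
\OO_{\bS}(\Gamma)/\OO_{\bS}=\sExt^1(\OO_\Gamma,\OO_{\bS})=\omega_\Gamma\otimes K^{-1}.
\]
Since $H^1(\OO_{\bS})=0$, we get
\[
T_\Gamma\PP=H^0(\omega_\Gamma\otimes K^{-1}),\qquad T^*_\Gamma\PP=H^1(\OO_\Gamma\otimes K).
\]

Let $\OO'$ be a sheaf of algebras with $\OO_\Gamma\subset\OO'\subset\nu_*\OO_{\tG}$. We have $H^0(\OO'\otimes K)=0$, because $\deg\nu^*K=-k<0$. Hence
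\[
W(\OO'):=\ker\bigl(H^1(\OO_\Gamma\otimes K)\to H^1(\OO'\otimes K)\bigr)=H^0\bigl((\OO'/\OO_\Gamma)\otimes K\bigr).
\]
Put $W_\Gamma:=W(\nu_*\OO_{\tG})$. Its codimension in $T^*_\Gamma\PP$ is
\begin{equation}\label{eq:codim}
h^1(\tG,\nu^*K)=k+h-1 .
\end{equation}

If $E\in M_\beta$ lies over $\Gamma$, then $F=\pi_*E$ is a torsion-free $\OO_\Gamma$-module of rank one. So $\OO_\Gamma\subset\sEnd F\subset\nu_*\OO_{\tG}$.

\begin{lem}\label{lem:derivative}
The kernel of $\sigma^*\colon T_\Gamma^*\PP\to T_E^*M_\beta$ is contained in $W(\sEnd F)$. The two are equal if $S=\bS$.
\end{lem}

\begin{proof}
The ideal of $\Gamma$ annihilates $E$, since $E$ is a quotient of $\pi^*F$. Scalar multiplication therefore defines a morphism
\[
u\colon\OO_\Gamma\longrightarrow\mathcal R:=R\pi_*R\sHom(E,E).
\]
As $\pi$ is crepant, Grothendieck duality gives $R\sHom(\mathcal R,\OO_{\bS})\cong\mathcal R$. So the dual of $u$ is a morphism $\mathcal R\to\omega_\Gamma\otimes K^{-1}[-1]$. On cohomology it induces a map
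\[
u^\vee\colon\Ext^1(E,E)\to H^0(\omega_\Gamma\otimes K^{-1}).
\]
This is the Serre transpose of the map $H^1(\OO_\Gamma\otimes K)\to\Ext^1(E,E\otimes K)$ induced by $u$.

We claim that $u^\vee=\pm d\sigma$. Since $\omega_\Gamma$ is torsion-free, it suffices to compare the two sections near a general point of $\Gamma$. There $\pi$ is an isomorphism and $E\cong\OO/(s)$. Both maps send the first order deformation $\OO[\epsilon]/(s+\epsilon s')$ to the class of $s'/s$, up to a fixed sign. This proves the claim.

Thus $\ker\sigma^*$ is the kernel of $H^1(\OO_\Gamma\otimes K)\to\Ext^1(E,E\otimes K)$. Compose this map with $R\pi_*\colon\Ext^1(E,E\otimes K)\to\Ext^1(F,F\otimes K)$, which is the identity if $S=\bS$. The composite factors as
\[
H^1(\OO_\Gamma\otimes K)\to H^1(\sEnd F\otimes K)\to\Ext^1(F,F\otimes K).
\]
The second arrow is injective by the local-to-global spectral sequence. The lemma follows.
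\end{proof}

Trivialize $K$ near the singular points of $\Gamma$. An element $\eta\in W_\Gamma$ is then represented by a function on $\tG$ near their preimages. We call $\eta$ \emph{generating} if this function generates $\nu_*\OO_{\tG}$ as an $\OO_\Gamma$-algebra at every singular point.

A general $\eta$ is generating. Indeed, the fibre of $\nu_*\OO_{\tG}$ at a singular point is a product of algebras $\C[z]/(z^m)$, one for each branch. It is generated by any function with distinct values and non-zero derivatives on the branches, and Nakayama's lemma applies. Conversely, a generating element takes distinct values on the branches through a point.

We put
\[
J_\Gamma:=\{\nu_*\LL\mid\LL\in\Pic^h\tG\}\subset Y .
\]
These sheaves do lie in $Y$, because the push-forward of $\LL$ to the strict transform of $\Gamma$ is a stable sheaf on $S$. The variety $J_\Gamma$ is homeomorphic to the Jacobian of $\tG$. If $W(\sEnd F)$ contains a generating element, then $\sEnd F=\nu_*\OO_{\tG}$, and hence $F\in J_\Gamma$.

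\subsection{The vanishing cycles}\label{subsec:vanishing}

Let $L\subset\PP$ be a general linear subspace of codimension $c$. By Bertini's theorem, $\sigma\colon M_\beta\to\PP$ is transverse to $L$ for all $\beta\in\B$. So $M_\beta(L):=\sigma^{-1}(L)$ is smooth of dimension $d_\beta:=\beta^2+1-c$.

Moreover $L$ cuts each $Y_\gamma^\circ$ in codimension $c$. Hence the restriction of $\rho_\beta$ to $M_\beta(L)$ is still semismall. Put $\II_\gamma^L:=\II_\gamma|_L[-c]$. By Theorem~\ref{thm:decomp} and base change,
\begin{equation}\label{eq:decompL}
R\rho_{\beta*}\C_{M_\beta(L)}[d_\beta]\cong\bigoplus_\gamma\II_\gamma^L\otimes V(\gamma)[\beta].
\end{equation}
Taking $\beta=\gamma$, we see that each $\II_\gamma^L$ is perverse.

Fix an integral curve $\Gamma\in L$ of genus $g$. By \eqref{eq:codim} we have
\begin{equation}\label{eq:dimW}
\dim W_\Gamma=\dim L .
\end{equation}
Let $\ell$ be an affine function on an affine chart of $L$, with $\ell(\Gamma)=0$ and with general differential $\xi\in T_\Gamma^*L$. We also write $\ell$ for its pull-backs. Let $Z_\beta$ be the set of critical points of $\ell$ on $M_\beta(L)$ which lie over $\Gamma$.

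\begin{lem}\label{lem:critical}
For each $\beta\in\B$ the following hold.
\begin{enumerate}
\item Over a small neighbourhood of $\Gamma$, every critical point of $\ell$ on $M_\beta(L)$ lies in $Z_\beta$.
\item We have $\rho_\beta(Z_\beta)\subset J_\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Lambda\subset T^*L$ be the set of covectors whose pull-back vanishes at some point of $M_\beta(L)$. It is closed, because $\sigma$ is proper. The tautological one-form vanishes on its smooth locus, so $\dim\Lambda\le\dim L$. Hence every irreducible component of $\Lambda$ other than $T_\Gamma^*L$ meets $T^*_\Gamma L$ in a proper closed subset. A general $\xi$ avoids these subsets, and (1) follows.

(2) Let $E\in Z_\beta$ and $F=\pi_*E$. By transversality, $\xi$ extends to a covector $\eta\in T^*_\Gamma\PP$ with $\sigma^*\eta=0$ in $T_E^*M_\beta$. By Lemma~\ref{lem:derivative}, $\eta\in W(\sEnd F)\subset W_\Gamma$.

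If the restriction map $W_\Gamma\to T^*_\Gamma L$ is not surjective, then a general $\xi$ has no such extension, and $Z_\beta$ is empty. Otherwise the map is bijective by \eqref{eq:dimW}. Then $\eta$ is a general element of $W_\Gamma$, so it is generating. Hence $F\in J_\Gamma$.
\end{proof}

\begin{prop}\label{prop:constant}
For each dominant $\gamma\in\B$ there is an integer $m_\gamma\ge0$ such that, over a neighbourhood of $\Gamma$,
\[
\phi_\ell\,\II_\gamma^L\cong\C_{J_\Gamma}^{\,m_\gamma}[g].
\]
\end{prop}

\begin{proof}
By \eqref{eq:decompL}, the perverse sheaf $\mathcal P:=\phi_\ell\II_\gamma^L$ is a direct summand of $R\rho_{\gamma*}\phi_\ell\C[d_\gamma]$. By Lemma~\ref{lem:critical}, it is supported on $J_\Gamma$ near the fibre over $\Gamma$.

The integral curves in $\PP$ form a flat projective family over an open subset of $\PP$. Its relative $\Pic^0$ is a smooth group scheme $G$. Over this open subset, $G$ acts on $Y$ by tensor product. We have $(F\otimes\mathcal A)^\circ=F^\circ\otimes\pi^*\mathcal A$ for $\mathcal A\in G$, so the action preserves $Y_\gamma$.

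Let $a,p\colon G\times_\PP Y\to Y$ be the action and the projection. Both are smooth and commute with the maps to $\PP$. Hence $a^*\II_\gamma\cong p^*\II_\gamma$, and therefore $a^*\mathcal P\cong p^*\mathcal P$.

The set $J_\Gamma$ is a single orbit of $\Pic^0\Gamma$. Its stabilizer is the kernel of $\Pic^0\Gamma\to\Pic^0\tG$, which is connected. The cohomology sheaves of $\mathcal P$ become constant on $\Pic^0\Gamma$ under the orbit map, so they are constant on $J_\Gamma$. By perversity they are concentrated in degree $-g$.
\end{proof}

\begin{definition}
We put $V_\Gamma:=\bigoplus_\gamma V(\gamma)^{\oplus m_\gamma}$.
\end{definition}

Applying $\phi_\ell$ to \eqref{eq:decompL} gives, for all $\beta\in\B$,
\begin{equation}\label{eq:special}
\Phi^*(Z_\beta,\ell)\cong H^{*+g}(J_\Gamma,\C)\otimes V_\Gamma[\beta].
\end{equation}

\subsection{The case of a smooth del Pezzo surface}

\begin{prop}\label{prop:immersed}
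In the setting of \S\ref{subsec:vanishing}, let $S=X_r$. Then $Z_\beta=J_\Gamma$ and
\[
\Phi^*(Z_\beta,\ell)\cong H^{*+g}(J_\Gamma,\C).
\]
\end{prop}

\begin{proof}
Let $E=\nu_*\LL\in J_\Gamma$. By Lemma~\ref{lem:derivative}, the kernel of $\sigma^*$ at $E$ is $W_\Gamma$. Transversality and \eqref{eq:dimW} show that $W_\Gamma\to T_\Gamma^*L$ is bijective. So $\xi$ is the restriction of a generating element $\eta\in W_\Gamma$, and $E$ is critical. Together with Lemma~\ref{lem:critical}, this gives $Z_\beta=J_\Gamma$. It also shows that the image of $d\sigma$ meets $T_\Gamma L$ trivially, so that $T_EM_\beta(L)=\ker d\sigma$.

We compute the Hessian of $\ell$ at $E$. By Lemma~\ref{lem:severi}, $\Gamma$ is immersed. Near a singular point let $s_b$ be the equations of the branches $b$, so that $E\cong\bigoplus_b\OO/(s_b)$ analytically. We have an exact sequence
\[
0\to H^1(\OO_{\tG})\to\Ext^1(E,E)\to H^0(\sExt^1(E,E))\to0 .
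\]
The subspace $\ker d\sigma$ is the preimage of the sections of the torsion of $\sExt^1(E,E)$. These sections form the space
\[
\mathcal T:=\bigoplus_{b\ne b'}\OO/(s_b,s_{b'}),
\]
where the sum is over ordered pairs of branches through a common point. Thus $\ker d\sigma$ is an extension of $\mathcal T$ by a space of dimension $g$.

Take an arc $E_\tau$ in $M_\beta(L)$ through $E$. Near a singular point, $E_\tau$ is the cokernel of a matrix
\[
\operatorname{diag}(s_b)+\tau A+\tau^2A'+O(\tau^3).
\]
The entries $A_{bb'}$ with $b\ne b'$ give the image of the tangent vector in $\mathcal T$. The support does not move to first order, so $A_{bb}\in(s_b)$. After rescaling the rows we may assume $A_{bb}=0$. Taking determinants, we find that $\sigma(E_\tau)=\Gamma+\tau^2\psi+O(\tau^3)$. Here $\psi\in T_\Gamma L\subset H^0(\OO(\Gamma)/\OO)$ is given locally by
\[
\psi=\sum_b\frac{A'_{bb}}{s_b}-\sum_{\{b,b'\}}\frac{A_{bb'}A_{b'b}}{s_bs_{b'}} .
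\]

Represent $\eta$ on each branch $b$ by a local holomorphic $2$-form $\eta_b$. Up to a constant, the Serre pairing $\langle\eta,\psi\rangle$ is computed as follows. Take the Poincar\'e residue of $\psi\eta_b$ along $b$, take its residue at the singular point, and sum over $b$. The terms $A'_{bb}/s_b$ contribute nothing. The two iterated residues attached to a pair $\{b,b'\}$ are opposite to each other. Therefore
\[
\ell(E_\tau)=\tau^2\sum_{\{b,b'\}}\pm\Res\frac{A_{bb'}A_{b'b}\,(\eta_b-\eta_{b'})}{s_b\,s_{b'}}+O(\tau^3),
\]
where $\Res$ is the Grothendieck residue.

Since $\eta$ is generating, $\eta_b-\eta_{b'}$ does not vanish at the singular point. By local duality, the quadratic form above is non-degenerate on $\mathcal T$. So the Hessian has a kernel of dimension $g=\dim J_\Gamma$, and $\ell$ is a Morse--Bott function along $J_\Gamma$. Hence $\phi_\ell\C[d_\beta]$ has rank one on $J_\Gamma$. It is constant by Proposition~\ref{prop:constant}.
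\end{proof}

\section{Comparison with the curve counts}\label{sec:comparison}

\subsection{The deformation}\label{subsec:deformation}

Fix $\beta\in\B$. Moving the centres of the blow-ups gives a smooth projective family $(X_t)$ over a polydisc, with $X_0=S$ and with general member $X_r$. Let $\mathcal M$ be the relative moduli space of stable sheaves of class $\beta$. It is proper over the polydisc. By Lemma~\ref{lem:smooth} it is also smooth over the polydisc, after shrinking. If $M_\beta$ is empty, both sides of the formula in Theorem~\ref{thm:ADE} vanish. So we assume that it is not.

Choose points of $S\setminus\bigcup C_i$ such that evaluation at them embeds $\PP$ in a projective space $\PP^N$. Extend these points to sections of the family, and trivialize $\OO(\beta)$ along the sections. For small $t$, evaluation embeds the linear system $|\beta|$ of $X_t$ in $\PP^N$. The support maps then form a holomorphic map $\sigma\colon\mathcal M\to\PP^N$.

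Write $L=\PP\cap L_0$, with $L_0\subset\PP^N$ linear of codimension $c$. For each curve $\Gamma\in L$ of genus $g$, extend its function $\ell$ to an affine function on an affine chart of $\PP^N$. We enlarge the polydisc so that $t$ also parametrizes all small perturbations $L_t$ of $L_0$ and $\ell_t$ of $\ell$. The manifolds
\[
M_t:=\{E\in\mathcal M\text{ on }X_t\mid\sigma(E)\in L_t\}
\]
form a smooth proper family with $M_0=M_\beta(L)$. For general $t$, the results of \S\ref{sec:rep} apply to $X_t$, $L_t$ and $\ell_t$.

For each $\Gamma$ take a small closed ball $\mathbb B_\Gamma\subset\PP^N$ centred at $\Gamma$. We require that the balls are disjoint, that Lemma~\ref{lem:critical}(1) holds over them, and that $\mathbb B_\Gamma\cap\PP$ consists of integral curves.

\begin{lem}\label{lem:limit}
For small general $t$ the following hold.
\begin{enumerate}
\item Every integral curve of genus $g$ and class $\beta$ on $X_t$ which lies in $L_t$ lies in one of the balls $\mathbb B_\Gamma$.
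\item Every curve of class $\beta$ on $X_t$ which lies in some $\mathbb B_\Gamma$ is integral.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A limit of such curves as $t\to0$ is the image cycle of a stable map of genus $g$ to $S$. Its push-forward to $\bS$ is a divisor in $L$ of genus at most $g$. By Lemma~\ref{lem:severi}, it is one of the curves $\Gamma$.

(2) A non-integral curve on $X_t$ is a sum of two effective divisors of positive degree. The same then holds for any limit of such curves. The push-forward of the limit to $\bS$ is therefore not integral, so it does not lie in $\mathbb B_\Gamma$.
\end{proof}

Fix $\Gamma$, and let $Z_t$ be the critical locus of $\ell_t$ on $B_t:=M_t\cap\sigma^{-1}(\mathbb B_\Gamma)$. Thus $Z_0=Z_\beta$. By compactness, $Z_t$ lies in any given neighbourhood of $Z_0$ in $\mathcal M$ when $t$ is small.

\begin{lem}\label{lem:conservation}
For small $t$ we have $\Phi^*(Z_t,\ell_t)\cong\Phi^*(Z_0,\ell)$.
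\end{lem}

\begin{proof}
A real algebraic function on a real algebraic manifold has finitely many critical values. So, if the radius of $\mathbb B_\Gamma$ is small, $\partial B_0$ is smooth and transverse to $\ell^{-1}(0)$. Take a small closed disc $D\subset\C$ around $0$, and a point $z\in\partial D$. For small $t$, the boundary $\partial B_t$ is transverse to the fibres of $\ell_t$ over $D$, and all critical values of $\ell_t$ on $B_t$ lie in the interior of $D$. By Ehresmann's theorem, the pair
\[
\bigl(B_t\cap\ell_t^{-1}(D),\ B_t\cap\ell_t^{-1}(z)\bigr)
\]
is independent of $t$ up to homeomorphism. Its relative cohomology, shifted by $d_\beta$, is the direct sum of the vanishing cohomologies at the critical values. This sum is $\Phi^*(Z_t,\ell_t)$.
\end{proof}

\begin{lem}\label{lem:genus}
For small general $t$ we have $Z_t=\bigsqcup_CJ_C$. Here $C$ runs over the integral curves of genus $g$ and class $\beta$ on $X_t$ which lie in $L_t\cap\mathbb B_\Gamma$.
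\end{lem}

\begin{proof}
By Proposition~\ref{prop:immersed}, the critical locus over such a curve $C$ is $J_C$. We must show that there are no other critical points.

Let $E\in Z_t$ have support $C$. The curve $C$ is integral by Lemma~\ref{lem:limit}(2), and its genus $h$ is at least $g$ by Lemma~\ref{lem:severi}. By Lemma~\ref{lem:derivative}, the differential of $\ell_t$ on $L_t\cap|\beta|$ at $C$ extends to an element of $W_C$. The equality in the same lemma shows that all sheaves in $J_C$ are then critical. So $J_C\subset Z_t$, and it suffices to prove that $h\le g$.

Let $\mathcal E$ be a universal sheaf over $\mathcal M$, and let $q$ be the projection to $\mathcal M$. Put
\[
\Theta:=c_1\bigl(Rq_*(\mathcal E\otimes K^{-1})\bigr)-(k+1)\,c_1(Rq_*\mathcal E)\in H^2(\mathcal M,\C).
\]
Since $\chi(E\otimes K^{-1})=k+1$ and $\chi(E)=1$, this class does not change if $\mathcal E$ is twisted by a line bundle from $\mathcal M$.

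By Lemma~\ref{lem:push}, the restriction of $\Theta$ to $M_\beta$ is the pull-back of the class on $\overline M$ given by the same formula. We have $\rho_\beta(Z_0)\subset J_\Gamma$ and $\dim J_\Gamma=g$. Hence $\Theta^{g+1}$ vanishes on $Z_0$. It then vanishes on a neighbourhood of $Z_0$, and so on $Z_t$ for small $t$.

On the other hand, the family of sheaves over $J_C$ is the push-forward of a Poincar\'e bundle on $\Pic^h\widetilde C\times\widetilde C$. Normalize this bundle at a point of $\widetilde C$. By Grothendieck--Riemann--Roch, both first Chern classes in the definition of $\Theta$ equal $-\theta$, where $\theta$ is the principal polarization. So $\Theta$ restricts to $k\theta$ on $J_C$. We conclude that $\theta^{g+1}=0$, that is, $h\le g$.
\end{proof}

\subsection{Proofs of the main theorems}\label{subsec:final}

\begin{proof}[Proof of Theorem~\ref{thm:ADE}]
Fix $\beta\in\B$ and a small general $t$. Let $n_\Gamma$ be the number of curves $C$ in Lemma~\ref{lem:genus}. By Lemma~\ref{lem:limit}(1), we have $N^g(\beta)=\sum_\Gamma n_\Gamma$.

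By Lemma~\ref{lem:genus} and Proposition~\ref{prop:immersed}, the total dimension of $\Phi^*(Z_t,\ell_t)$ is $4^gn_\Gamma$. By Lemma~\ref{lem:conservation} and \eqref{eq:special}, it is also $4^g\dim V_\Gamma[\beta]$. Hence $n_\Gamma=\dim V_\Gamma[\beta]$. The representation $V_\Gamma$ was defined independently of $\beta$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a flex of a smooth plane cubic. Blow up $r$ times, each time at the point over the flex on the strict transform of the cubic. On the resulting surface $S$, the class $-K$ contains an integral curve of self-intersection $9-r>0$. So $-K$ is nef.

All the classes \eqref{eq:simple} are $(-2)$-curves on $S$, the last one being the strict transform of the inflectional tangent. They form a basis of $K^\perp$. Hence $\g=E_r$, and the classes of degree $k$ form a single coset $\B$. Now apply Theorem~\ref{thm:ADE} and put $V_k^g:=\bigoplus_\Gamma V_\Gamma$.
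\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) By the Weyl character formula, the sum is the multiplicity in $V^g_k$ of the irreducible representation of highest weight $\lambda$.

(2) Let $\gamma$ be as in the statement. Then $\dim|\gamma|=k+g-1$, and a general member is smooth and connected. So $N^g(\gamma)=1$.

Any class $\beta$ of degree $k$ with $N^g(\beta)\ne0$ has arithmetic genus at least $g$. Hence $\beta^2\ge\gamma^2$. The squared length of $\wt\beta$ is $k^2/K^2-\beta^2$. Thus $\wt\gamma$ is a dominant weight of $V^g_k$ of maximal length. It is therefore the highest weight of an irreducible summand. Different classes $\gamma$ give non-isomorphic summands, and (2) follows.
\end{proof}

\begin{thebibliography}{KMV}

\bibitem[AB]{AB} D.~Abramovich and A.~Bertram, \emph{The formula $12=10+2\times1$ and its generalizations: counting rational curves on $\mathbb F_2$}, Contemp. Math. \textbf{276} (2001).

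\bibitem[Be]{Be} A.~Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. \textbf{97} (1999).

\bibitem[BM]{BM} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque \textbf{101--102} (1983).

\bibitem[Br]{Br} E.~Brugall\'e, \emph{Floor diagrams relative to a conic, and GW--W invariants of Del Pezzo surfaces}, Adv. Math. \textbf{279} (2015).

\bibitem[BP]{BP} E.~Brugall\'e and N.~Puignau, \emph{On Welschinger invariants of symplectic 4-manifolds}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem[dCM]{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem[Di]{Di} A.~Dimca, \emph{Sheaves in Topology}, Springer, 2004.

\bibitem[FGS]{FGS} B.~Fantechi, L.~G\"ottsche and D.~van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. \textbf{8} (1999).

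\bibitem[GP]{GP} L.~G\"ottsche and R.~Pandharipande, \emph{The quantum cohomology of blow-ups of $\PP^2$ and enumerative geometry}, J. Differential Geom. \textbf{48} (1998).

\bibitem[HM]{HM} J.~Harris and I.~Morrison, \emph{Moduli of Curves}, Springer, 1998.

\bibitem[HKP]{HKP} M.-X.~Huang, A.~Klemm and M.~Poretschkin, \emph{Refined stable pair invariants for E-, M- and $[p,q]$-strings}, J. High Energy Phys. (2013), no.~11.

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[KV]{KV} M.~Kapranov and E.~Vasserot, \emph{Kleinian singularities, derived categories and Hall algebras}, Math. Ann. \textbf{316} (2000).

\bibitem[Ka]{Ka} S.~Katz, \emph{Genus zero Gopakumar--Vafa invariants of contractible curves}, J. Differential Geom. \textbf{79} (2008).

\bibitem[KMV]{KMV} A.~Klemm, P.~Mayr and C.~Vafa, \emph{BPS states of exceptional non-critical strings}, arXiv:hep-th/9607139.

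\bibitem[Lu]{Lu} G.~Lusztig, \emph{On quiver varieties}, Adv. Math. \textbf{136} (1998).

\bibitem[MS]{MS} L.~Migliorini and V.~Shende, \emph{Higher discriminants and the topology of algebraic maps}, Algebr. Geom. \textbf{5} (2018).

\bibitem[MoS]{MoS} D.~R.~Morrison and N.~Seiberg, \emph{Extremal transitions and five-dimensional supersymmetric field theories}, Nuclear Phys. B \textbf{483} (1997).

\bibitem[N94]{N94} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. \textbf{76} (1994).

\bibitem[N98]{N98} H.~Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. \textbf{91} (1998).

\bibitem[N03]{N03} H.~Nakajima, \emph{Convolution on homology groups of moduli spaces of sheaves on K3 surfaces}, Contemp. Math. \textbf{322} (2003).

\bibitem[ST]{ST} A.~Savage and P.~Tingley, \emph{Quiver grassmannians, quiver varieties and the preprojective algebra}, Pacific J. Math. \textbf{251} (2011).

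\bibitem[Si]{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem[Va]{Va} R.~Vakil, \emph{Counting curves on rational surfaces}, Manuscripta Math. \textbf{102} (2000).

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. \textbf{122} (2004).

\bibitem[YZ]{YZ} S.-T.~Yau and E.~Zaslow, \emph{BPS states, string duality, and nodal curves on K3}, Nuclear Phys. B \textbf{471} (1996).

\bibitem[Yo]{Yo} K.~Yoshioka, \emph{An action of a Lie algebra on the homology groups of moduli spaces of stable sheaves}, Adv. Stud. Pure Math. \textbf{58} (2010).

\end{thebibliography}

\end{document}
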